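\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amstext}
\usepackage[a4paper,margin=32mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\ptl}{\partial}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\escpr}[1]{\langle#1\rangle}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\intt}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
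\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stable surfaces of locally finite area in $\hh^1$]{Stable surfaces of locally finite area\\ in the sub-Riemannian Heisenberg group $\hh^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stable surfaces in the Heisenberg group $\hh^1$, assuming no regularity beyond local finiteness of the sub-Riemannian area. Stability means minimality up to second order among nearby sets, and singular points are detected by a density of the perimeter measure. We show that the regular part of a stable surface is locally Lipschitz, is foliated by horizontal segments, and satisfies a sharp pointwise estimate. It follows that a complete connected stable surface without singular points, orientable or not, is a vertical plane. We also prove that a stable set of locally finite perimeter whose singular set has zero length is bounded by parallel planes. The condition of zero length is optimal.
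\end{abstract}

\maketitle

\section{Introduction}

The stable Bernstein problem in the first Heisenberg group $\hh^1$ asks whether vertical planes are the only complete stable surfaces without singular points. In the class $C^2$ it was solved by Barone Adesi, Serra Cassano and Vittone \cite{BSV} for intrinsic graphs, by Danielli, Garofalo, Nhieu and Pauls \cite{DGNP} for embedded surfaces, and by Hurtado, Ritor\'e and Rosales \cite{HRR}, who also allowed singular points. Galli and Ritor\'e \cite[Thm.~5.1]{GR} proved that a complete oriented stable surface of class $C^1$ without singular points is a vertical plane.

The regularity was later lowered to Euclidean Lipschitz by Nicolussi and Serra Cassano \cite{NSC} for entire intrinsic graphs, and by Giovannardi and Ritor\'e \cite{GiR} for complete oriented surfaces. Nicolussi Golo, Serra Cassano and Vedovato \cite{NSV} treated entire graphs of class $W^{1,q}_{\rm loc}$, $q>4$, with exponentially integrable vertical derivative. Young \cite{Y} showed that an entire intrinsic graph which is both ruled and area-minimizing is a vertical plane. In $\hh^n$, $n\ge2$, there are smooth counterexamples, due to Giovannardi and Verzellesi \cite{GV}.

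Each of these positive results assumes either Euclidean derivatives or a foliation by lines. The boundary of a set of finite sub-Riemannian perimeter need have neither, even if it is an $\hh$-regular surface in the sense of \cite{FSSC}. Whether area-minimizing $\hh$-regular graphs are ruled, and whether the entire ones are planes, is asked in \cite{NSV} and \cite{Y}.

In this paper we remove the regularity and orientability hypotheses from the theorem of Galli and Ritor\'e, and we find the largest singular sets, in terms of Hausdorff measure, that are compatible with flatness. No bound on the area growth is assumed. Two notions have to be formulated without derivatives.

We call a set $E$ \emph{stable} if, on each compact region, modifying $E$ within Euclidean distance $\eps$ of its boundary lowers the perimeter by at most $o(\eps^2)$. Perimeter minimizers are stable. So are the $C^1$ surfaces without singular points which are stable in the sense of \cite{GR}, see Remark~\ref{rem:c1}. At low regularity it is not enough to test a graph $u$ with the variations $u+sf$, $f$ smooth, since a non-planar entire $\hh$-regular graph passes that test \cite[Thm.~8.1]{NSC}.

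We call a boundary point \emph{regular} if, uniformly near it, the perimeter in Euclidean balls of radius $r$ centered on the boundary is of larger order than $r^3$. The other points are \emph{singular}. On a $C^2$ surface these are exactly the points with horizontal tangent plane. An $\hh$-regular surface has no singular points.

Our local result is contained in Theorems~\ref{thm:regularity} and \ref{thm:local}:
\begin{quotation}
The regular part of a stable surface is locally a Euclidean Lipschitz intrinsic graph, foliated by horizontal segments. Its unit normal satisfies the sharp estimate $|\escpr{N,T}|\le |N_h|/d$, where $d$ is the distance to the nearest end of the segment.
\end{quotation}
From it we deduce in Theorem~\ref{thm:main}:
\begin{quotation}
A complete connected stable surface of locally finite area in $\hh^1$ without singular points is a vertical plane.
\end{quotation}
Singular points are allowed in Theorem~\ref{thm:length}:
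\begin{quotation}
Let $E\subset\hh^1$ be a stable set of locally finite perimeter whose singular set has zero one-dimensional Hausdorff measure. Then $\ptl E$ is a locally finite union of parallel planes.
\end{quotation}
There are non-planar minimizers whose singular set is an arbitrarily short segment, see Remark~\ref{rem:sharp}. We do not classify the stable sets whose singular set has positive length.

The proof has three parts. First, stability provides an approximate calibration. Mollifying it, we show that the perimeter measure decomposes along horizontal lines, with densities that are polynomials of degree at most two. This is a weak form of the Codazzi type equation of \cite{CHMY,GR}. Lifting the measure to the bundle of directions is an idea from kinetic formulations such as \cite{JOP}.

Second, we study ruled graphs. Their description by parabolas and the localization of the second variation on single lines come from \cite{BSV,GR,NSC}. The second variation does not detect lines on which the density has a double zero. We exclude them by taking the union and the intersection with a small vertical translate and then pushing the resulting crease. Comparisons with cut-off translates, and a related notion of stability, were used for nonlocal perimeters by Cinti, Serra and Valdinoci \cite{CSV}. Young \cite{Y} used other piecewise ruled competitors for graphical strips.

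Third, we use Smirnov's decomposition theorem \cite{S} to assemble the lines into sheets, and show that different sheets cannot meet.

Section~\ref{sec:prelim} contains definitions and elementary facts. The three parts of the proof occupy Sections~\ref{sec:lines}, \ref{sec:second} and \ref{sec:regularity}. The global theorems are proved in Section~\ref{sec:global}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{The Heisenberg group}
As in \cite{GR}, $\hh^1$ is $\rr^3$ with exponential coordinates $(x,y,t)$ and the left-invariant orthonormal frame $X=\ptl_x+y\,\ptl_t$, $Y=\ptl_y-x\,\ptl_t$, $T=\ptl_t$. \emph{Planes} are affine planes in these coordinates, and \emph{rotations} are rotations about the $t$-axis. A plane is either vertical, or it is the union $H_p$ of the horizontal lines through a point $p$.

We compute in the coordinates $(x,y,z)$, where $z=(t+xy)/2$. Then
\[
(x,y,z)*(x',y',z')=(x+x',y+y',z+z'+yx'),\qquad X=\ptl_x+y\,\ptl_z,\quad Y=\ptl_y,\quad T=\tfrac12\ptl_z,
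\]
and we use the Haar measure $dx\,dy\,dz$. Distances, balls $B(p,r)$ and the Hausdorff measure $\mathcal H^1$ are Euclidean. Using the Riemannian distance instead would change nothing.

Let $\PP$ be the space of real polynomials of degree at most two. The horizontal lines not tangent to $Y$ are the curves $x\mapsto(x,\chi'(x),\chi(x))$ with $\chi\in\PP$. We identify such a line with $\chi$.

\subsection{Perimeter and singular points}
Write $\nabla_h=(X,Y)$. A set $E$ has locally finite perimeter in an open set $\Om$ if $\nabla_h\one_E=\nu\mu$, with $\mu$ a Radon measure on $\Om$ and $\nu=(\nu_1,\nu_2)$ a unit vector. We put $P(E,O)=\mu(O)$. We denote by $\ptl E$ the support of $\mu$ in $\Om$, and we take $\one_E$ locally constant in $\Om\setminus\ptl E$. For a $C^1$ boundary $\Sg$ with Riemannian unit normal $N$, the measure $2\mu$ is the area element $|N_h|\,d\Sg$ of \cite{GR}, where $N_h$ is the horizontal part of $N$.

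We shall use the coarea formula \cite{GN}, and the fact that $\mu$ vanishes on sets of zero three-dimensional Carnot--Carath\'eodory Hausdorff measure \cite{FSSC}. In particular $\mu$ vanishes on $\mathcal H^1$-null sets. If $\Phi$ is a contact diffeomorphism and $d_h\Phi$ is the matrix of its differential on the horizontal planes, a change of variables gives
\begin{equation}
\label{eq:contact}
P(\Phi(E),\Phi(O))=\int_O\big|((d_h\Phi)^{-1})^{t}\,\nu\big|\,|\det d\Phi|\,d\mu .
\end{equation}
So the perimeter varies smoothly along smooth families of contact diffeomorphisms.

A point of $\ptl E$ is \emph{regular} if it has a neighborhood $O$ such that
\begin{equation}
\label{eq:regular}
\lim_{r\to0}\ \inf_{q\in O\cap\ptl E}\frac{\mu(B(q,r))}{r^3}=\infty .
\end{equation}
The remaining points form the \emph{singular set} $S$, which is closed in $\Om$. If $\ptl E$ is $C^2$, then $\mu(B(q,r))$ is of order $r^2$ where $N_h\ne0$, and it is $O(r^3)$ if $N_h(q)=0$. So in that case $S$ is the usual singular set.

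\subsection{Surfaces}
A \emph{surface of locally finite area}, or just a \emph{surface}, is a topological $2$-manifold $\Sg$ without boundary, with a continuous map to $\hh^1$, which is covered by pieces. A \emph{piece} is an open subset of $\Sg$ mapped homeomorphically onto $\ptl E$, for some set $E$ of locally finite perimeter in some open set $\Om$. Thus $\Sg$ need not be embedded, proper or orientable. It has \emph{no singular points} if it is covered by pieces with empty singular set. It is \emph{complete} if every divergent curve in $\Sg$ has infinite Riemannian length.

The \emph{intrinsic graph} of a continuous function $u$ on an open set $D$ of the $(x,z)$-plane is $G_u=\{y=u(x,z)\}$. If $u\in W^{1,1}_{\rm loc}(D)$, the perimeter of the epigraph $\{y>u\}$ is \cite[Thm.~3.4]{MSV}
\[
A(u)=\int F(u_x+uu_z)\,dx\,dz,\qquad F(b):=(1+b^2)^{1/2}.
\]

A surface is \emph{$\hh$-regular} if it is locally the zero set of a continuous function $f$ with $\nabla_hf$ continuous and nowhere zero. By the implicit function theorem \cite{FSSC}, $\nu=\pm\nabla_hf/|\nabla_hf|$. Moreover, where $\nu_2\neq0$ the surface is locally a graph $G_u$, and on it $\mu=F(b)\,dx\,dz$ with $b=-\nu_1/\nu_2$. Every $C^1$ surface with $N_h\ne0$ is $\hh$-regular.

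\begin{lemma}
\label{lem:hregular}
An $\hh$-regular surface has no singular points.
\end{lemma}

\begin{proof}
After a rotation the surface is locally a graph. Taylor's formula for $f$ shows that two of its points $p=(x,y,z)$ and $(x',y',z')$ satisfy, locally uniformly,
\[
y'-y-b(p)(x'-x)=o\big(|x'-x|+|z'-z-y(x'-x)|^{1/2}\big).
\]
Fix $M>0$. For small $r$, the graph over $\{|x'-x|<r,\ |z'-z-y(x'-x)|<Mr^2\}$ therefore lies in $B(p,Cr)$, with $C$ independent of $M$. Its area is at least $4Mr^3$.
\end{proof}

We call a surface \emph{ruled} if it is $\hh$-regular and each of its points is interior to a horizontal segment contained in it. Such a segment is orthogonal to $\nu$. Hence the maximal ones, the \emph{rulings}, partition the surface.

\subsection{Stability}
Let $E$ have locally finite perimeter in $\Om$. For $\Om'\Subset\Om$ open, let $\delta(\eps,\Om')$ be the supremum of $P(E,\Om')-P(E',\Om')$ over all sets $E'$ that coincide with $E$ outside a compact subset of $\Om'\cap\{\dist(\cdot,\ptl E)<\eps\}$. We say that $E$ is \emph{stable} in $\Om$ if
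\begin{equation}
\label{eq:stable}
\delta(\eps,\Om')=o(\eps^2)\quad\text{as }\eps\to0,\qquad\text{for every }\Om'\Subset\Om .
\end{equation}
A surface is \emph{stable} if the sets bounded by all its pieces are stable. Stability passes to smaller open sets and to complements. If $E$ is stable and $\ptl E$ is $\hh$-regular, then $\ptl E$ is a stable surface, because a set bounded by one of its pieces agrees locally with $E$ or with its complement.

\subsection{Ruled strips}
Let $I$ and $J=[\tau_-,\tau_+]$ be compact intervals. A \emph{strip} is a Lipschitz curve $J\ni\tau\mapsto\chi_\tau\in\PP$ whose derivative $w_\tau:=\ptl_\tau\chi_\tau$ satisfies, for a.e.\ $\tau$,
\[
w_\tau\ge0\ \text{ on }I,\qquad\int_Iw_\tau\,dx=1 .
\]
The second condition only fixes the parameterization. Primes will denote derivatives with respect to $x$. The strip is \emph{strict} if $\chi_\tau<\chi_\sg$ on $I$ whenever $\tau<\sg$.

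If $R\in\PP$ is non-negative on $I$, then on each compact subinterval of $\intt I$ we have
\begin{equation}
\label{eq:glaeser}
|R'|^2\le CR\int_IR\,dx .
\end{equation}
So on such a subinterval $|w_\tau'|^2\le Cw_\tau$, and the functions $\sqrt{w_\tau}$ are uniformly Lipschitz. Also, two parabolas of the strip that meet over $\intt I$ are tangent there. Hence
\[
u(x,\chi_\tau(x)):=\chi_\tau'(x)
\]
defines a continuous function on $D:=\{(x,z):x\in\intt I,\ \chi_{\tau_-}(x)<z<\chi_{\tau_+}(x)\}$. We also refer to $G_u$ as the strip, and to the lines $\chi_\tau$ as its rulings. The strip is \emph{stable} if $\{y>u\}$ is stable in some open set in which its boundary is $G_u$.

A \emph{vertex} is a point of $D$, or of $G_u$, lying on more than one ruling. The rulings through a vertex with abscissa $x_0$ correspond to an interval of parameters, on which $w_\tau=c\,(x-x_0)^2$. So there are at most countably many vertices. Off the vertices we regard $\tau$, $w$ and $b:=\chi''_\tau$ as functions on $D$. We have $dx\,dz=w\,dx\,d\tau$. For a function $f$ on $D$ we put
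\[
\tilde f(x,\tau):=f(x,\chi_\tau(x)),\qquad L_uf:=f_x+(uf)_z .
\]

\begin{lemma}
\label{lem:strip}
Every strip has the following properties.
\begin{enumerate}
\item $u\in W^{1,2}_{\rm loc}(D)$, with $u_z=w'/w$ and $u_x+uu_z=b$.
\item $\int F'(b)\,L_uf\,dx\,dz=0$ for every continuous $f\in W^{1,2}(D)$ with compact support.
\item If $p\in G_u$ is not a vertex, then $b$ is continuous at $p$, and the area of $G_u\cap B(p,r)$ divided by $r^3$ tends to $\infty$ as $r\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f\in C_0^\infty(D)$. Since $\ptl_\tau\tilde f=wf_z$, we have
\[
\int uf_z\,dx\,dz=\iint\chi'\,\ptl_\tau\tilde f\,dx\,d\tau=-\iint w'\tilde f\,dx\,d\tau .
\]
So $u_z=w'/w$, which is in $L^2_{\rm loc}(D)$ by \eqref{eq:glaeser}. It follows that $L_uf\,dx\,dz=(w\tilde f)'\,dx\,d\tau$. Integrating this against $u=\chi'$ gives $u_x+uu_z=b$. Integrating it against $F'(b)$ gives (2) for smooth $f$, and then in general by approximation.

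For (3), let $p$ lie on $\chi_\tau$ and have abscissa $x_0$. A point of $D$ converging to the projection of $p$ lies on a ruling $\chi_\sg$ with $\sg\to\tau$, so $b$ is continuous at $p$. If the point satisfies $|x-x_0|<r$ and $|z-\chi_\tau(x)|<Mr^2$, then $|\chi'_\sg(x)-\chi'_\tau(x)|=o(r)$ by \eqref{eq:glaeser}. We conclude as in Lemma~\ref{lem:hregular}.
\end{proof}

\begin{lemma}
\label{lem:chart}
In a ruled surface, every compact segment $\Ga$ of a ruling has a neighborhood which is, after a rotation, a strict strip.
\end{lemma}

\begin{proof}
Enlarge $\Ga$ slightly and rotate so that it is tangent to $X$. Let $I$ be its interval of abscissae. Along $\Ga$ we have $\nu=\pm Y$, so the projection to the $(x,z)$-plane is a local homeomorphism near $\Ga$. It is injective on $\Ga$, hence on a neighborhood of $\Ga$, and this neighborhood is a graph.

Fix $x_0\in I$. Since $\nu$ is continuous, the rulings through the points near $\Ga$ with abscissa $x_0$ form a continuous family of parabolas which stay in the domain of the graph over $I$. By connectedness these rulings lie in the graph over all of $I$. They are disjoint, so the parabolas are strictly ordered. Parameterize them by $\tau=\int_I\chi$. The resulting curve is Lipschitz because $\int_I|\cdot|$ is a norm on $\PP$.
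\end{proof}

\section{Calibrations and horizontal lines}
\label{sec:lines}

Let $\hat\mu$ be the image of $\mu$ under the map $p\mapsto(p,\nu(p))\in\Om\times\sph^1$. On the half-circle $\nu_2>0$ we use the coordinate $b=-\nu_1/\nu_2$, and we denote by $\mu_+$ the measure $\nu_2\hat\mu$ on $\Om\times\rr$. Let $\DD:=X+bY$. The goal of this section is the following result.

\begin{theorem}
\label{thm:kinetic}
Let $E$ be stable in $\Om$. For all $\psi,\varphi\in C_0^\infty((\Om\setminus S)\times\rr)$ we have
\begin{gather}
\label{eq:k1}
\int\DD^3\psi\,d\mu_+=0,\\
\label{eq:k2}
\int\big\{\varphi_z-\DD(\varphi_y)+\DD^2(\varphi_b)\big\}\,d\mu_+=0 .
\end{gather}
\end{theorem}

We shall mollify by left translations, which commute with $X$ and $Y$. In exponential coordinates, let $\rho$ be an even smooth probability density, positive exactly on the open unit ball. Put $\rho_h(g)=h^{-3}\rho(g/h)$ and $k_h(p,q)=\rho_h(q*p^{-1})$. Then
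\[
\int f(g*p)\,\rho_h(g)\,dg=\int k_h(p,q)f(q)\,dq,
\]
and $k_h$ has integral one in each variable. For $p$ in a bounded set there is $a\ge1$ such that
\begin{equation}
\label{eq:kernel}
\begin{gathered}
k_h=0\ \text{ if }|p-q|\ge ah/2,\qquad k_h\ge ch^{-3}\ \text{ if }|p-q|\le h/a,\\
k_h+h\,|\nabla_pk_h|\le Ch^{-3}.
\end{gathered}
\end{equation}
Here and below $\nabla$ is the full Euclidean gradient.

\begin{lemma}
\label{lem:calibration}
Let $E$ be stable in $\Om$ and let $B\Subset\Om$ be a ball. For every small $h>0$ there is a measurable field $V=(V_1,V_2)$ on $O=B\cap\{\dist(\cdot,\ptl E)<h\}$ such that $|V|\le1$, $XV_1+YV_2=0$ in the sense of distributions, and
\begin{equation}
\label{eq:calibration}
\int_{\ptl E}\int_{B\cap B(r,h)}\big(1-V(q)\cdot\nu(r)\big)\,dq\,d\mu(r)\le Ch^5,
\end{equation}
with $C$ independent of $h$.
\end{lemma}

\begin{proof}
Take $B\Subset\Om'\Subset\Om$. The contact vector fields are the fields $\phi\,\ptl_z+(X\phi)Y-(Y\phi)X$, and the right-invariant fields are among them. Cutting off their functions $\phi$, we obtain contact diffeomorphisms $\Phi_g$ which depend smoothly on $g$, with $\Phi_0$ the identity, and which are the identity outside a fixed compact subset of $\Om'$. For small $g$ we have $\Phi_g(p)=g*p$ on $B$. Put
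\[
U=\int\one_E\circ\Phi_g\ \rho_{ah}(g)\,dg,\qquad m=\int|\nabla_h(\one_E\circ\Phi_g)|\,\rho_{ah}(g)\,dg .
\]
Then $|\nabla_hU|\le m$ as measures. By \eqref{eq:contact} and the evenness of $\rho$,
\[
m(\Om')\le P(E,\Om')+Ch^2 .
\]

Let $\psi\in C_0^\infty(O)$. For $0<s<1$, the set $\{U+\psi>s\}$ is a competitor in \eqref{eq:stable} with $\eps=Ch$. The coarea formula gives
\[
P(E,\Om')-Ch^2\le|\nabla_h(U+\psi)|(\Om')\le\int_O|\nabla_h(U+\psi)|+m(\Om')-m(O).
\]
So the distance in $L^1(O;\rr^2)$ from $\nabla_hU$ to the subspace $\{\nabla_h\psi\}$ is at least $m(O)-Ch^2$. By the Hahn--Banach theorem there is a divergence-free $V$ with $|V|\le1$ and $\int_OV\cdot\nabla_hU\ge m(O)-Ch^2$.

On $B$ we have $\nabla_hU(q)=\int k_{ah}(q,r)\,\nu(r)\,d\mu(r)$, and $m$ has density $\int k_{ah}(q,r)\,d\mu(r)$. Hence
\[
\int_O\int\big(1-V(q)\cdot\nu(r)\big)\,k_{ah}(q,r)\,d\mu(r)\,dq\le Ch^2,
\]
and \eqref{eq:calibration} follows from \eqref{eq:kernel}.
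\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kinetic}]
We may assume that $\psi$ and $\varphi$ are supported in $B'\times\rr$, for balls $B'\Subset B\Subset\Om\setminus S$. Let $V$ be given by Lemma~\ref{lem:calibration} with $3ah$ in place of $h$. On $O:=B'\cap\{\dist(\cdot,\ptl E)<ah\}$ define
\[
U(p)=\int k_h(p,q)\,\one_E(q)\,dq,\qquad W(p)=\int k_h(p,q)\,V(q)\,dq .
\]
These functions are smooth, $XW_1+YW_2=0$, and $dU=0$ where $\dist(\cdot,\ptl E)>ah/2$.

\emph{Step 1. Estimates for $W$.} For $p\in O$ and $r\in\ptl E$ put
\[
\gamma(p,r)^2=h^{-5}\int_{B(p,ah)}\big(1-V(q)\cdot\nu(r)\big)\,dq .
\]
Let $G(p)^2$ be the $\mu$-average of $\gamma(p,\cdot)^2$ over $B(p,2ah)$, and let $M(p)=h^{-3}\mu(B(p,2ah))$. Fubini's theorem and \eqref{eq:calibration} give the first bound in
\begin{equation}
\label{eq:GM}
\int_O(1+G^2)\,M\le C,\qquad\lim_{h\to0}\int_OG^2=0 .
\end{equation}
The second follows from it, because $\inf_OM\to\infty$ by \eqref{eq:regular}.

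We have $|V-\nu|^2\le2(1-V\cdot\nu)$ and $\nabla W(p)=\int\nabla_pk_h(p,q)\,(V(q)-\nu(r))\,dq$. Therefore
\begin{equation}
\label{eq:W}
|W(p)-\nu(r)|\le Ch\gamma,\qquad|\nabla W(p)|\le C\gamma,\qquad|\nabla(\nu(r)\cdot W)(p)|\le Ch\gamma^2 .
\end{equation}
These imply $|\nabla|W|^2|\le Ch\gamma^2$. Averaging in $r$ we get
\begin{equation}
\label{eq:W2}
|\nabla W|\le CG,\qquad\big|\nabla|W|^2\big|\le ChG^2 .
\end{equation}

Where $W_2>0$, put $\beta=-W_1/W_2$ and $\DD_h=X+\beta Y$. The estimates below are needed only where $|W|\ge1/2$ and $\beta$ lies in a fixed bounded interval, so that $W_2\ge c>0$. Since $W$ is divergence-free, a direct computation gives
\[
\DD_h\beta=\frac{(W_1X+W_2Y)|W|^2}{2W_2^3}.
\]
Moreover $W\cdot(1,\beta)=0$, so that
\[
\DD_hU(p)=\int k_h(p,r)\,\big(\nu(r)-W(p)\big)\cdot(1,\beta(p))\,d\mu(r).
\]
From \eqref{eq:kernel}, \eqref{eq:W} and \eqref{eq:W2} we obtain
\begin{equation}
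\label{eq:derivatives}
\begin{gathered}
|\DD_h\beta|\le ChG^2,\qquad|\nabla\beta|\le CG,\\
|\DD_hU|\le ChGM,\qquad|U_y|\le CM,\qquad|U_z|\le C/h .
\end{gathered}
\end{equation}

\emph{Step 2. Stokes' theorem.} On $\hh^1\times\rr$ consider the forms
\[
\theta_0=dz-y\,dx,\qquad\theta_1=dy-b\,dx,\qquad\theta_2=db .
\]
They satisfy $d\theta_0=dx\wedge\theta_1$ and $d\theta_1=dx\wedge\theta_2$, and for any function $f$ we have $df=\DD f\,dx+f_z\theta_0+f_y\theta_1+f_b\theta_2$. Put $\psi_1=\varphi_b-\DD\psi$, $\psi_0=\varphi_y-\DD\psi_1$, and
\[
\omega=\varphi\,dx+\psi_0\,\theta_0+\psi_1\,\theta_1+\psi\,\theta_2 .
\]
Then, for some smooth functions $c_{ij}$ with compact support,
\[
d\omega=\Psi\,dx\wedge\theta_0+\sum_{i<j}c_{ij}\,\theta_i\wedge\theta_j,\qquad\Psi:=\DD^3\psi-\varphi_z+\DD(\varphi_y)-\DD^2(\varphi_b).
\]

Pull these forms back by $p\mapsto(p,\beta(p))$. Let $\eta$ be a smooth function that vanishes on $[0,1/4]$ and has $\eta(1)=1$. The form $\eta(|W|^2)\,\omega$, extended by zero where $W_2\le0$, is smooth in $O$. Its product with $dU$ has compact support in $O$. Hence
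\begin{equation}
\label{eq:stokes}
\int_OdU\wedge d\big(\eta(|W|^2)\,\omega\big)=0 .
\end{equation}
The coframe $dx,\theta_1,\theta_0$ is dual to $\DD_h,\ptl_y,\ptl_z$. So \eqref{eq:W2} and \eqref{eq:derivatives} give
\begin{align*}
|dU\wedge\theta_0\wedge\theta_1|&=|\DD_hU|\le ChGM,\\
|dU\wedge\theta_0\wedge\theta_2|&=|\beta_y\,\DD_hU-U_y\,\DD_h\beta|\le ChG^2M,\\
|dU\wedge\theta_1\wedge\theta_2|&=|\beta_z\,\DD_hU-U_z\,\DD_h\beta|\le C\,(hM+1)\,G^2,\\
|dU\wedge d(\eta(|W|^2))\wedge\omega|&\le C\,(M+h^{-1})\,hG^2 .
\end{align*}
By \eqref{eq:GM}, the integrals of these four terms tend to zero as $h\to0$. Up to sign, the remaining term in \eqref{eq:stokes} is
\[
\int_O\eta(|W|^2)\,\Psi(p,\beta)\,U_y\,dp=\int\!\!\int_O\eta(|W(p)|^2)\,\Psi(p,\beta(p))\,k_h(p,r)\,dp\ \nu_2(r)\,d\mu(r).
\]
The product $\eta\Psi$ is a Lipschitz function of $(p,W)$. By \eqref{eq:W}, the last integral differs from $\int\Psi\,d\mu_+$ by at most $Ch\int_O(1+G)M$, which tends to zero. So $\int\Psi\,d\mu_+=0$, and this gives \eqref{eq:k1} and \eqref{eq:k2}.
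\end{proof}

\section{The second variation for ruled strips}
\label{sec:second}

For $R\in\PP$, let $R[x_1,x_2]=R(x_1)+\frac12R'(x_1)(x_2-x_1)$ be its polar form. It is symmetric and affine in each variable, and $R[x,x]=R(x)$. In this section we prove the following result.

\begin{theorem}
\label{thm:strip}
A stable strip has no vertices. If it is strict, then for a.e.\ $\tau$
\begin{equation}
\label{eq:polar}
w_\tau[x_1,x_2]>0\qquad\text{for all }x_1,x_2\in\intt I .
\end{equation}
\end{theorem}

Areas are computed over a fixed relatively compact subset of $D$ containing the supports of the variations. Let $f\in C_0^\infty(D)$. Replacing $u$ by $u+sf$ changes $b$ into $b+sL_uf+s^2ff_z$. An integration by parts in $\tau$ gives
\[
\int2F'(b)ff_z\,dx\,dz=-\iint F''(b)\,w''\tilde f^2\,dx\,d\tau .
\]
So Lemma~\ref{lem:strip} and dominated convergence yield $A(u+sf)=A(u)+\frac12s^2\QQ(f)+o(s^2)$, where
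\begin{equation}
\label{eq:Q}
\QQ(f)=\iint F''(b)\,\Big\{\frac{((w\tilde f)')^2}{w}-w''\tilde f^2\Big\}\,dx\,d\tau .
\end{equation}
If $f$ is supported in a fixed compact set, \eqref{eq:glaeser} also gives
\begin{equation}
\label{eq:N}
\int(L_uf)^2+\Big|\int2F'(b)ff_z\Big|\le C\NN(f),\qquad\NN(f):=\iint\big\{w\,(\tilde f')^2+\tilde f^2\big\}\,dx\,d\tau .
\end{equation}

The next lemma is an instance of the commutator estimate of DiPerna and Lions \cite{DL}.

\begin{lemma}
\label{lem:approx}
On a strict strip, let $\tilde f$ and $\tilde f'$ be continuous, with compact support in $\intt(I\times J)$. Then the mollifications $f_j=f*\eta_j$ in the $(x,z)$-plane converge uniformly to $f$, and $\NN(f_j-f)\to0$. In particular $\QQ(f_j)\to\QQ(f)$.
\end{lemma}

\begin{proof}
The map $(x,\tau)\mapsto(x,\chi_\tau(x))$ is a homeomorphism, so $f$ and $\tilde f'$ are continuous functions on $D$. A change of variables shows that $L_uf=\tilde f'+u_zf$ in the sense of distributions. Hence the value of $(\ptl_x+u\ptl_z)f_j-\tilde f'*\eta_j$ at $p\in D$ is
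\[
\int\big(f(q)-f(p)\big)\Big\{\big(u(p)-u(q)\big)\,\ptl_z\eta_j(p-q)+u_z(q)\,\eta_j(p-q)\Big\}\,dq .
\]
This tends to zero in $L^2$, because $f$ is uniformly continuous and $u\in W^{1,2}_{\rm loc}$.
\end{proof}

\begin{lemma}
\label{lem:conjugate}
Suppose that a strict strip has $w_\tau>0$ on $\intt I$ for a.e.\ $\tau$, and that $\QQ\ge0$ on $C_0^\infty(D)$. Then \eqref{eq:polar} holds for a.e.\ $\tau$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:approx} we may insert $\tilde f=\zeta(x)\,g(\tau)$ in \eqref{eq:Q}, with $g$ continuous. Let $\zeta$ run over a countable dense family. We find that, for a.e.\ $\tau$, the polynomial $w=w_\tau$ satisfies
\[
\int\Big\{\frac{((w\zeta)')^2}{w}-w''\zeta^2\Big\}\,dx\ge0
\]
for all Lipschitz functions $\zeta$ with compact support in $\intt I$.

Take $w\zeta=R:=(x-x_1)(x_2-x)$ on $[x_1,x_2]$, and $\zeta=0$ elsewhere. The function $wR''-w'R'+w''R$ is constant, and its value at $x_1$ is $-2w[x_1,x_2]$. Integrating by parts, the inequality becomes
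\[
2\,w[x_1,x_2]\int_{x_1}^{x_2}\frac{R}{w^2}\,dx\ge0 .
\]
So $w[x_1,\cdot]$ is affine, non-negative on $I$ and positive at $x_1$. Hence it is positive on $\intt I$.
\end{proof}

It remains to exclude zeros of $w$. For $\eps>0$ let $u_\eps(x,z)=u(x,z+\eps)$, $b_\eps(x,z)=b(x,z+\eps)$ and $v=u_\eps-u$. For non-negative $f\in C_0^\infty(D)$ and small $\eps$, put
\begin{equation}
\label{eq:crease}
\mathcal I_\eps(f)=\lim_{\kappa\to0}\frac1\kappa\int_{\{|v|<\kappa\}}f\,\big(F'(b_\eps)-F'(b)\big)(b_\eps-b)\,dx\,dz .
\end{equation}
The integrand is non-negative. This quantity measures the angle at which the strip crosses its vertical translate.

\begin{lemma}
\label{lem:upper}
The limit \eqref{eq:crease} exists. If the strip is stable and $K_0\subset D$ is compact, there is $C$ such that
\[
M\,\limsup_{\eps\to0}\frac{\mathcal I_\eps(f)}\eps\le C\,\big(1+M^2\NN(f)\big)
\]
for all $M>0$ and all smooth $f\ge0$ supported in $K_0$.
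\end{lemma}

\begin{proof}
Let $H(v)=\max\{-1,\min\{1,v/\kappa\}\}$. Apply Lemma~\ref{lem:strip}(2) to $u_\eps$ and to $u$ with the test function $fH(v)$, and subtract. We have
\[
v_x+u_\eps v_z=b_\eps-b-v\,u_z,\qquad v_x+uv_z=b_\eps-b-v\,(u_\eps)_z .
\]
The function $v\,\frac{dH}{dv}(v)$ is bounded by $1$ and tends to zero pointwise as $\kappa\to0$. So the limit exists, and
\begin{equation}
\label{eq:crease2}
\mathcal I_\eps(f)=-\int\sgn(v)\,\big\{F'(b_\eps)\,L_{u_\eps}f-F'(b)\,L_uf\big\}\,dx\,dz .
\end{equation}

Take $\phi\in C_0^\infty(D)$ equal to $1$ near $K_0$. For small $|\eps|$ the map
\[
(x,y,z)\mapsto\big(x,\ y-\eps\,(\phi_x+y\phi_z),\ z-\eps\phi\big)
\]
is a contact diffeomorphism. It sends $G_u$ to the graph of a continuous function of class $W^{1,2}_{\rm loc}$. This function equals $u_\eps$ near $K_0$, and we denote it by $u_\eps$ in the rest of this proof. By \eqref{eq:contact}, $A(u_\eps)$ is smooth in $\eps$. By stability its derivative at $0$ vanishes. Hence $A(u_\eps)\le A(u)+C\eps^2$.

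Let $u^+=\max\{u,u_\eps\}$, $u^-=\min\{u,u_\eps\}$ and $s=M\eps$. Then $A(u^+)+A(u^-)=A(u)+A(u_\eps)$. The region between $G_u$ and $G_{u_\eps}$ is swept out by the graphs $G_{u_{\eps'}}$ with $0\le\eps'\le\eps$. So the epigraphs of $u^++sf$ and $u^--sf$ differ from that of $u$ only within distance $O(\eps)$ of $G_u$. Using stability, Taylor's formula with $F''\le1$, \eqref{eq:crease2} and \eqref{eq:N}, we get
\begin{align*}
-o(\eps^2)&\le A(u^++sf)+A(u^--sf)-2A(u)\\
&\le C\eps^2-s\,\mathcal I_\eps(f)+s^2\int\Big\{\big(F'(b)+F'(b_\eps)\big)ff_z+\frac{(L_uf)^2+(L_{u_\eps}f)^2}2\Big\}+o(\eps^2)\\
&\le C\eps^2-s\,\mathcal I_\eps(f)+Cs^2\NN(f)+o(\eps^2).
\end{align*}
Dividing by $\eps^2$ gives the result.
\end{proof}

\begin{lemma}
\label{lem:lower}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] the strip has a vertex;
\item[(b)] the strip is strict, and $w_\tau$ has a zero in $\intt I$ for a set of $\tau$ of positive measure.
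\end{enumerate}
Then there are $c>0$ and smooth functions $f_j\ge0$, supported in a fixed compact subset of $D$, such that $\NN(f_j)\to0$ and $\liminf_{\eps\to0}\mathcal I_\eps(f_j)/\eps\ge c$ for every $j$.
\end{lemma}

\begin{proof}
\emph{Step 1. The test functions.} We choose a compact set $K\subset\intt J$ of positive measure on which $w_\tau$ is a multiple of $(x-x_0(\tau))^2$, with $x_0:K\to\intt I$ continuous. In case (a), let $[\tau_1,\tau_2]$ be the set of parameters of the rulings through the vertex, and let $K$ be a compact interval in $(\tau_1,\tau_2)$. In case (b) we use the theorems of Lusin and Egorov, and we require also that $\chi$ be uniformly differentiable at the points of $K$. Let
\[
\Ga=\{(x_0(\tau),\chi_\tau(x_0(\tau))):\tau\in K\}\subset D .
\]

We claim that there are smooth functions $f\ge0$, supported in a fixed compact set, with $f>1/2$ on $\Ga$ and $\NN(f)$ arbitrarily small. Fix a non-negative $\zeta\in C_0^\infty(-1,1)$ with $\zeta(0)=1$. In case (a) take
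\[
f=\zeta\Big(\frac{x-x_0}r\Big)\,\zeta\Big(\frac{z-\chi_{\tau_1}(x)}{r^2}\Big).
\]
Then $|\tilde f'|\le C/r$ by \eqref{eq:glaeser}, and the support of $f$ has area at most $4r^3$. So $\NN(f)\le Cr$.

In case (b), extend $x_0$ continuously to $J$ with values in a compact subinterval of $\intt I$. Take $\tilde f=\zeta((x-x_0(\tau))/r)\,g(\tau)$, where $0\le g\le1$ is continuous and equals $1$ on $K$. Then
\[
\NN(f)\le Cr+C\,|\supp g\setminus K|/r .
\]
Choose first $r$ and then $g$, and apply Lemma~\ref{lem:approx}. This proves the claim.

We now fix such an $f$ and bound $\mathcal I_\eps(f)$ from below for small $\eps$. The constants will not depend on $f$ or $\eps$.

\emph{Step 2. The curve along which the strip meets its translate.} Extend $\chi$ to $\tau\in\rr$ by setting $w_\tau=1/|I|$ outside $J$. Put
\[
\varrho(\tau,\sg)=\min_I(\chi_\sg-\chi_\tau),\qquad d(\la)=\min\{d\ge0:\varrho(\la-d,\la+d)\ge\eps\}.
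\]
The function $\varrho$ is continuous, and it does not decrease when $[\tau,\sg]$ is enlarged. So $d$ is positive, bounded and $1$-Lipschitz. The functions $\tau=\la-d(\la)$ and $\sg=\la+d(\la)$ are non-decreasing, and $\varrho(\tau,\sg)=\eps$. For $\tau_*\in K$ let $\mathcal A(\tau_*)$ be the compact interval $\{\la:\tau\le\tau_*\le\sg\}$. Let $\mathcal A$ be the union of these intervals.

We claim that as $\eps\to0$, uniformly for $\tau_*\in K$ and $\la\in\mathcal A(\tau_*)$, we have $[\tau,\sg]\subset\intt J$ and
\begin{equation}
\label{eq:quotient}
\frac{\chi_\sg-\chi_\tau}{\sg-\tau}\longrightarrow w_{\tau_*}.
\end{equation}
In case (b) this holds because $d\to0$ uniformly. In case (a), for each $\delta>0$ the numbers $\varrho(\tau_*,\tau_2+\delta)$ and $\varrho(\tau_1-\delta,\tau_*)$ have a positive lower bound on $K$. So $[\tau,\sg]\subset[\tau_1-\delta,\tau_2+\delta]$ for small $\eps$. Also $[\tau,\sg]\not\subset[\tau_1,\tau_2]$, since $\varrho(\tau_1,\tau_2)=0$. So $\sg-\tau$ is bounded below, and \eqref{eq:quotient} follows because $w_\tau$ does not depend on $\tau\in(\tau_1,\tau_2)$.

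Consequently, for $\la\in\mathcal A(\tau_*)$ and small $\eps$,
\[
\Delta:=\chi_\sg-\chi_\tau=\eps+\tfrac12\Delta''\,(x-\xi)^2,\qquad\Delta''\ge c\,(\sg-\tau),
\]
where $\xi=\xi(\la)$ is close to $x_0(\tau_*)$. The point $(\xi,\chi_\tau(\xi))$ is close to $\Ga$, so $f>1/2$ there. Denote derivatives with respect to $\la$ by dots, and put
\[
\vartheta(\la)=w_\tau(\xi)\,\dot\tau+w_\sg(\xi)\,\dot\sg .
\]

\emph{Step 3. We show that}
\begin{equation}
\label{eq:fatou}
\mathcal I_\eps(f)\ge c\int_{\mathcal A}(\sg-\tau)\,\vartheta\,d\la .
\end{equation}
Fix $\la\in\mathcal A$, and suppose that $(\xi,\chi_\sg(\xi))$ is not a vertex. For $x$ near $\xi$ choose $r$ with $\chi_r(x)=\chi_\tau(x)+\eps$. Then $r\to\sg$ as $x\to\xi$, and $(\chi_\sg-\chi_r)(x)=\frac12\Delta''(x-\xi)^2$. By \eqref{eq:glaeser},
\[
v(x,\chi_\tau(x))=\Delta'(x)-(\chi_\sg-\chi_r)'(x)=\Delta''\,(x-\xi)+o(|x-\xi|).
\]
Write the integral in \eqref{eq:crease} with $dx\,dz=w\,dx\,d\tau$. The contribution of the ruling $\chi_\tau$ then has lower limit at least
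\[
2f(\xi,\chi_\tau(\xi))\,\big(F'(\chi''_\sg)-F'(\chi''_\tau)\big)\,w_\tau(\xi)\ge c\,(\sg-\tau)\,w_\tau(\xi).
\]
For a vertex $(x_1,z_1)$, we have $w_\tau(x_1)=0$ for a.e.\ $\tau$ with $\chi_\tau(x_1)=z_1-\eps$. So the last bound also holds for almost all the excluded $\tau$. Fatou's lemma and the substitution $\tau=\tau(\la)$ give \eqref{eq:fatou} for the first summand of $\vartheta$. Integrating along the rulings $\chi_\sg-\eps$ of $u_\eps$ gives it for the second.

\emph{Step 4. We show that $\Theta:=\int_{\mathcal A(\tau_*)}\vartheta\,d\la\ge c\,\eps$ for every $\tau_*\in K$.} Let $d_*$ and $\xi_*$ be the values of $d$ and $\xi$ at $\la=\tau_*$. The function $\xi$ is Lipschitz. Differentiating $\Delta'(\xi)=0$ gives $\Delta''\dot\xi=w'_\tau(\xi)\dot\tau-w'_\sg(\xi)\dot\sg$. By \eqref{eq:glaeser},
\[
|\dot\xi|\le C\,\frac{\vartheta^{1/2}(\dot\tau+\dot\sg)^{1/2}}{\sg-\tau}.
\]
On the part $\la\ge\tau_*$ of $\mathcal A(\tau_*)$, the parameter $\tau$ runs over $[\tau_*-d_*,\tau_*]$, and $\sg-\tau\ge\sg-\tau_*\ge d_*$. So the integral of $(\dot\tau+\dot\sg)(\sg-\tau)^{-2}$ over this part is at most $2/d_*$. The same bound holds on the part $\la\le\tau_*$, where $\sg$ runs over $[\tau_*,\tau_*+d_*]$. By the Cauchy--Schwarz inequality,
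\[
|\xi-\xi_*|^2\le C\,\Theta/d_*\qquad\text{on }\mathcal A(\tau_*).
\]
Since $\sqrt{w_r}$ is uniformly Lipschitz, $w_r(\xi_*)\le2w_r(\xi)+C\Theta/d_*$. Substituting $r=\tau(\la)$ for $r\le\tau_*$ and $r=\sg(\la)$ for $r\ge\tau_*$, we conclude that
\[
\eps=\int_{\tau_*-d_*}^{\tau_*+d_*}w_r(\xi_*)\,dr\le C\,\Theta .
\]

Finally we integrate this inequality over $\tau_*\in K$. Each $\la$ belongs to $\mathcal A(\tau_*)$ only for $\tau_*\in[\tau,\sg]$. So $c\,\eps\,|K|\le\int_{\mathcal A}(\sg-\tau)\,\vartheta\,d\la$, and \eqref{eq:fatou} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strip}]
If (a) or (b) held for a stable strip, Lemmas~\ref{lem:upper} and \ref{lem:lower} would give $Mc\le C$ for every $M>0$. So there are no vertices, and in the strict case $w_\tau>0$ on $\intt I$ for a.e.\ $\tau$. Stability implies $\QQ\ge0$, so Lemma~\ref{lem:conjugate} applies.
\end{proof}

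\section{The regular part of a stable surface}
\label{sec:regularity}

\begin{theorem}
\label{thm:regularity}
If $E$ is stable in $\Om$, then $\ptl E\setminus S$ is a ruled surface.
\end{theorem}

This follows from Theorem~\ref{thm:kinetic} and the next proposition, applied in $\Om\setminus S$. The extra generality of the proposition will be used to remove singular points.

\begin{proposition}
\label{prop:sheets}
Let $E$ be stable in $\Om$, and suppose that $S$ contains no horizontal segment. Suppose also that, after any rotation, \eqref{eq:k1} holds for all $\psi\in C_0^\infty(\Om\times\rr)$. Then $\ptl E$ is a ruled surface.
\end{proposition}

\begin{proof}
For $p\in\ptl E$ let $A_p=\{\nu:(p,\nu)\in\supp\hat\mu\}$. This is a non-empty compact subset of $\sph^1$.

We identify $(x,y,z,b)$ with $(x,\chi)\in\rr\times\PP$, where $\chi(x)=z$, $\chi'(x)=y$ and $\chi''=b$. In these coordinates $\DD=\ptl_x$. For a strip $\chi$, let $\mu_\chi$ be the image of $w\,dx\,d\tau$ under $(x,\tau)\mapsto(x,\chi_\tau)$. We call a strip, in any rotated coordinates, a \emph{sheet} if $\mu_\chi\le\mu_+$. The area measure of a sheet is then at most $\mu$, and its normal agrees with $\nu$ almost everywhere on it. Its rulings, with their normals, lie in $\supp\hat\mu$.

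\emph{Step 1. Let $\nu\in A_p$ with $\nu_2>0$, and let $\chi^0$ be the line through $p$ orthogonal to $\nu$. Let $\mathcal K\subset\PP$ be a compact set of lines through $p$ containing $\chi^0$. Then there is a sheet with $x(p)\in\intt I$ which has $\chi^0$ as a ruling, and whose first and last rulings are not in $\mathcal K$.}

Choose $I$ and an open set $\mathcal V\supset\mathcal K$ with $I\times\mathcal V\Subset\Om\times\rr$. By \eqref{eq:k1}, on this product we have
\[
\mu_+=w_\chi(x)\,dx\,dm(\chi),
\]
where $m$ is a finite measure on $\mathcal V$, and $w_\chi\in\PP$ is non-negative on $I$ with $\int_Iw_\chi=1$.

Insert $\varphi=\zeta(x)\,g(\chi)$ in \eqref{eq:k2} and integrate by parts in $x$. Since $w\varphi_z+w'\varphi_y+w''\varphi_b=\zeta\,dg(w)$, we obtain
\[
\int\zeta\,dx\cdot\int dg(w_\chi)\,dm=0,
\]
provided the support of $\varphi$ avoids $S\times\rr$. Every line of $\mathcal V$ has a point over $\intt I$ which is not in $S$. So the vector measure $wm$ is divergence-free near each point of $\mathcal V$.

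Let $0\le g\le1$ be a smooth function with compact support in $\mathcal V$, equal to $1$ on an open set $\mathcal V'\supset\mathcal K$. Then $gwm$ is a normal $1$-current. It contains no cycles, since the linear function $\tau(\chi)=\int_I\chi$ has derivative $1$ along $w$. By Smirnov's theorem \cite{S}, see also \cite{PS}, a normal $1$-current without cycles is a superposition of oriented Lipschitz arcs, with no cancellation of mass or of boundary mass. In our case the arcs are therefore tangent to $w$ and have their endpoints outside $\mathcal V'$. Parameterized by $\tau$, they are strips. If $\pi$ is the superposition measure, then
\[
\int\mu_\chi\,d\pi(\chi)=g\,\mu_+\le\mu_+ .
\]

The projection of $\mu_+$ to $\Om$ is the positive part of $\ptl_y\one_E$. By slicing \cite[\S3.11]{AFP}, this is the integral with respect to $dx\,dz$ of the unit masses at the upward jumps of $y\mapsto\one_E(x,y,z)$. So there is a Borel set $\Xi\subset\Om\times\rr$ such that $\mu_+$ is the integral with respect to $dx\,dz$ of the counting measures on the fibers of $\Xi$. For $\pi$-a.e.\ strip, $\mu_\chi$ is concentrated on $\Xi$. As $\mu_\chi$ is the image of $dx\,dz$ under a section over $D$, it follows that $\mu_\chi\le\mu_+$.

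Since $\chi^0\in\supp m$, we have found sheets passing arbitrarily close to $\chi^0$ with endpoints outside $\mathcal V'$. They are uniformly Lipschitz, and the inequality $\mu_\chi\le\mu_+$ is preserved under uniform limits. A limit of them is the required sheet.

\emph{Step 2. Two sheets cannot share a non-degenerate continuum $\Ga$ on which, outside a countable set, their normals differ.}

Suppose they do. Some coordinate function maps $\Ga$ onto an interval. Lifting Lebesgue measure by a Borel section, and restricting to a small ball, we get a non-zero measure $\eta$ on $\Ga$ with $\eta(B(p,h))\le2h$ for all $p$ and $h$, and with compact support in a ball $B\Subset\Om$. With $V$ from Lemma~\ref{lem:calibration}, put
\[
e_h(p)=\int_{B(p,h/2)}\int_{B(p,h/2)}\big(1-V(q)\cdot\nu(r)\big)\,dq\,d\mu(r).
\]
By \eqref{eq:calibration}, $\int e_h\,d\eta\le Ch^6$.

Almost every $p$ with respect to $\eta$ is a vertex of neither sheet, and the two normals differ at $p$. For normals $\nu$, $\nu'$ of the two sheets at points near $p$,
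\[
(1-V\cdot\nu)+(1-V\cdot\nu')\ge2-|\nu+\nu'|\ge c(p)>0 .
\]
So $e_h(p)$ is at least a constant times $h^3$ times the smaller of the areas of the two sheets in $B(p,h/2)$. By Lemma~\ref{lem:strip}(3), $e_h(p)/h^6\to\infty$. This contradicts Fatou's lemma.

\emph{Step 3. The set $A_p$ is a point or an arc of length less than $\pi$.}

A ruling of a strip, other than the first and the last, lies in $G_u$ over $\intt I$ except for at most two points. So if $\nu$ and $-\nu$ were both in $A_p$, Step 1 would give two sheets that share a segment and have opposite normals on it. This contradicts Step 2. Hence each component $A$ of $A_p$ is a point or an arc of length less than $\pi$.

Rotate so that $A\subset\{\nu_2>0\}$, and apply Step 1 with $\mathcal K$ the set of lines through $p$ with normal in $A$. We get a sheet $G=G_u$. Its rulings through $p$ correspond to an interval $[\tau_1,\tau_2]$, so their normals lie in $A$. Therefore its first and last rulings miss $p$, and $p\in G$.

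Suppose that $A_p$ has another component $A'$, with corresponding sheet $G'$. Let $\ell$ be the last ruling of $G'$ through $p$. It is not a ruling of $G$, because $A_p$ contains no antipodal pair.

We check that $y-u$ changes sign along $\ell$ at $p$, and has an isolated zero there. This is clear if $\ell$ is tangent to $Y$. Otherwise $\ell$ is a parabola $R$, and $R''$ is not between $\chi''_{\tau_1}$ and $\chi''_{\tau_2}$. Say $R''>\chi''_{\tau_2}$, the other case being symmetric. For $x\neq x(p)$ close to $x(p)$ we have $R(x)=\chi_\sg(x)$, with $\sg>\tau_2$ close to $\tau_2$. The polynomial $R-\chi_\sg$ is convex, negative at $x(p)$ and zero at $x$. So $y-u=(R-\chi_\sg)'(x)$ has the sign of $x-x(p)$.

Take a short segment of $\ell$ around $p$, together with the corresponding segments of the rulings of $G'$ just after $\ell$. They are parameterized by a rectangle, and $y-u$ has opposite signs on two opposite sides of it. So the zero set of $y-u$ contains a continuum joining the other two sides. Its image in $G\cap G'$ contains $p$ and a point different from $p$. Near $p$ the normals of $G$ are close to $A$ and those of $G'$ are close to $A'$. This contradicts Step 2.

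\emph{Step 4. Conclusion.} With the rotation and the sheet $G_u$ of Step 3, we now have $A_p\subset\{\nu_2>0\}$. Since $\supp\hat\mu$ is closed, $\ptl_y\one_E\ge0$ near $p$. For a.e.\ $(x,z)$ the function $y\mapsto\one_E$ jumps at $u(x,z)$. So $E$ coincides near $p$ with the epigraph of $u$.

Shrinking $I$ around $x(p)$ and $J$ around $[\tau_1,\tau_2]$, we obtain a stable strip which is a neighborhood of $p$ in $\ptl E$. By Theorem~\ref{thm:strip} it has no vertices. So $u$ and $u_x+(u^2/2)_z=b$ are both continuous. The graph of such a function is $\hh$-regular \cite{BS}.
\end{proof}

We can now characterize stability. For graphical strips, the condition for being area-minimizing was found by Young \cite[Thm.~1.1]{Y}. The implication (2)$\Rightarrow$(3) below adapts his argument with monotone sets.

\begin{theorem}
\label{thm:local}
For a surface $\Sg$ without singular points, the following are equivalent.
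\begin{enumerate}
\item $\Sg$ is stable.
\item $\Sg$ is ruled, and every strict strip in $\Sg$ satisfies \eqref{eq:polar} for a.e.\ $\tau$.
\item For every piece of $\Sg$ and every $\Om'\Subset\Om$, we have $\delta(\eps,\Om')=0$ for small $\eps$.
\end{enumerate}
In that case $\Sg$ is locally the intrinsic graph of a Euclidean Lipschitz function, and its Riemannian unit normal satisfies
\begin{equation}
\label{eq:estimate}
\frac{|\escpr{N,T}|}{|N_h|}(p)\le\frac1{d(p)}\qquad\text{for a.e. }p\in\Sg,
\end{equation}
where $d(p)\in(0,\infty]$ is the length from $p$ to the nearest end of its ruling.
\end{theorem}

\begin{proof}
Theorems~\ref{thm:regularity} and \ref{thm:strip} show that (1) implies (2). Clearly (3) implies (1).

Assume (2). Let $\ptl E\subset\Om$ be a piece, and put $O=\Om'\cap\{\dist(\cdot,\ptl E)<\eps\}$. We claim that, for small $\eps$, every horizontal segment in $O$ with both ends on $\ptl E$ lies in a ruling.

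If not, there are such segments for $\eps\to0$ which do not lie in rulings, and which converge to a point or a horizontal segment of $\ptl E$. By Lemma~\ref{lem:chart} their ends eventually lie in one strict strip. The ends are on different rulings $\chi_\tau$, $\chi_\sg$, with abscissae $x_1$, $x_2$. The segment is not tangent to $Y$, because the strip is a graph. So it lies on a parabola $R$. The polynomial $R-\chi_\tau$ has a double zero at $x_1$, and $R-\chi_\sg$ has one at $x_2$. Both polar forms then vanish at $(x_1,x_2)$. Hence
\[
\int_\tau^\sg w_r[x_1,x_2]\,dr=(\chi_\sg-\chi_\tau)[x_1,x_2]=0,
\]
contrary to \eqref{eq:polar}. This proves the claim.

Let $U$ be a unit left-invariant horizontal vector field, and let $E'$ be a competitor. The set $\ptl E$ has zero volume. By the claim, for almost every integral line $\ell$ of $U$, the function $\one_E$ is monotone on each component of $\ell\cap O$. It agrees with $\one_{E'}$ near the ends of the component, so its variation is not larger than that of $\one_{E'}$. By slicing,
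\[
\int_O|\nu\cdot U|\,d\mu=|U\one_E|(O)\le|U\one_{E'}|(O).
\]
Averaging over $U$ gives $P(E,O)\le P(E',O)$. So (3) holds.

Finally, \eqref{eq:polar} gives $|w'(x)|\le2w(x)/\dist(x,\ptl I)$. By Lemma~\ref{lem:strip}(1), $u$ is locally Lipschitz. The normal $N$ is proportional to $-bX+Y-\frac12u_zT$. Hence
\begin{equation}
\label{eq:NT}
\frac{|\escpr{N,T}|}{|N_h|}=\frac{|w'|}{2wF(b)}\le\frac1{F(b)\dist(x,\ptl I)} .
\end{equation}
The last denominator is the length of the ruling from the point to the nearest side of the strip. For each rational $\delta>0$, Lemma~\ref{lem:chart} covers $\{d>\delta\}$ by countably many open subsets of strips on which this length exceeds $\delta$. This proves \eqref{eq:estimate}.
\end{proof}

The plane $t=0$ is area-minimizing. On this plane minus the origin, equality holds in \eqref{eq:estimate} at every point.

\begin{remark}
\label{rem:c1}
Let $\Sg$ be a $C^1$ surface with $N_h\ne0$ which is area-stationary and stable in the sense of \cite{GR}. It is ruled by \cite[Thm.~3.5]{GR}. In a strict strip $w'/w=u_z$ is locally bounded, so $w_\tau>0$ on $\intt I$ for a.e.\ $\tau$. Up to a constant factor, $\QQ(f)$ is the second derivative of the area along the horizontal field $fY$. So $\QQ\ge0$ by \cite[Thm.~4.1]{GR}. Lemma~\ref{lem:conjugate} and Theorem~\ref{thm:local} then show that $\Sg$ is stable in our sense. Hence Theorem~\ref{thm:main} below contains \cite[Thm.~5.1]{GR}.

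Conversely, \eqref{eq:stable} implies that along any compactly supported smooth flow the area of a $C^1$ boundary with $N_h\neq0$ has zero first derivative and non-negative second derivative.
\end{remark}

\section{Stable surfaces with few singular points}
\label{sec:global}

\begin{theorem}
\label{thm:main}
Let $\Sg$ be a complete connected stable surface of locally finite area in $\hh^1$, without singular points. Then $\Sg$ is a vertical plane.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:local}, $\Sg$ is ruled. If a ruling with a finite end accumulated at a point of $\Sg$, it could be continued inside a piece containing that point. So a finite end would give a divergent curve of finite length. By completeness $d\equiv\infty$.

By \eqref{eq:estimate} and \eqref{eq:NT}, $w'=0$ in every strict strip of $\Sg$. So the parabolas of the strip differ by constants, and the strip is an open subset of a vertical plane. By connectedness, $\Sg$ is mapped into one vertical plane by a local isometry. Since $\Sg$ is complete, this map is a covering, and hence a homeomorphism.
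\end{proof}

An entire graph is closed in $\hh^1$ and hence complete. So Lemma~\ref{lem:hregular} gives the following consequence.

\begin{corollary}
An entire $\hh$-regular intrinsic graph in $\hh^1$ which is stable, in particular one which is area-minimizing, is a vertical plane.
\end{corollary}

\begin{theorem}
\label{thm:length}
Let $E$ be a stable set of locally finite perimeter in $\hh^1$ whose singular set satisfies $\mathcal H^1(S)=0$. Then $\ptl E$ is a locally finite union of parallel planes.
\end{theorem}

\begin{proof}
By Theorems~\ref{thm:regularity} and \ref{thm:local}, $\Sg=\ptl E\setminus S$ is a stable ruled surface. Also $\mu(S)=0$. We orient the rulings by $Z=\nu_2X-\nu_1Y$, and we let $s$ be arc-length along them.

In a strict strip, \eqref{eq:polar} shows that $(s,\tau)$ are locally bi-Lipschitz coordinates. They orient $\Sg$, because $dz-y\,dx$ is positive on $\ptl_\tau$. If $\alpha$ is the angle of $Z$, so that $\tan\alpha=b$, then
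\begin{equation}
\label{eq:angle}
d\mu=w\,ds\,d\tau,\qquad\ptl_\tau\alpha=\frac{w''}{1+b^2}=\ptl_s^2w .
\end{equation}
By Lemma~\ref{lem:chart}, the polynomial $w$ is the same along a whole ruling, up to a positive factor. Cover $\Sg$ by countably many strips, and assign each ruling to the first strip that it meets. We obtain a measure $n$ on the set of rulings $\ell$ such that $d\mu=w_\ell(s)\,ds\,dn(\ell)$.

\emph{Step 1. Almost every ruling is a line on which $w$ is constant, or a half-line at whose end $w$ has a double zero.}

The ends of the rulings lie in $S$. Given a strip, consider the map $\Psi(x,\tau)=(x,\chi_\tau'(x),\chi_\tau(x))$ for all $x\in\rr$. Almost all of $J$ is covered by countably many compact sets $K$ on which $\chi$ is uniformly differentiable and $w$ is continuous. Near any point where $(w_\tau(x),w'_\tau(x))\ne(0,0)$, the restriction of $\Psi$ to $\rr\times K$ is bi-Lipschitz. Hence the set of such points that are mapped to $S$ is $\mathcal H^1$-null, and so is its projection to $J$.

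So for almost every ruling, each end is a double zero of $w$. There is at most one such zero. If the ruling has no ends, then $w$ is constant by \eqref{eq:estimate}.

On a half-line $\ell$ we measure $s$ from its end $p_\ell$, and we normalize $n$ so that $w_\ell=s^2$. Put $\epsilon_\ell=1$ if $\ell=\{s>0\}$, and $\epsilon_\ell=-1$ if $\ell=\{s<0\}$. Define
\[
\Lambda=\int_{\text{half-lines}}\epsilon_\ell\,\delta_{(p_\ell,\alpha_\ell)}\,dn(\ell).
\]
This is a signed Radon measure on $S\times\sph^1$, because $\mu$ is locally finite. Regard $Z$ as a vector field on $\hh^1\times\sph^1$, with $\alpha$ as the coordinate on $\sph^1$. Integrating by parts on each ruling, we get
\begin{equation}
\label{eq:defect}
\int Z^3\psi\,d\hat\mu=-2\int\psi\,d\Lambda\qquad\text{for all }\psi\in C_0^\infty(\hh^1\times\sph^1).
\end{equation}

\emph{Step 2. We have $\Lambda=\kappa\otimes d\alpha$ for a signed measure $\kappa$ on $S$.}

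Let $\phi\in C_0^\infty(\hh^1)$ be locally constant near $S$, and let $g\in C^\infty(\sph^1)$. The form $d\phi$ has compact support in the oriented Lipschitz surface $\Sg$. Stokes' theorem and \eqref{eq:angle} give
\[
0=\int_\Sg d\phi\wedge d(g(\alpha))=\int\frac{dg}{d\alpha}(\alpha_\ell)\,\ptl_s^2w_\ell\,\Big(\int_\ell Z\phi\,ds\Big)\,dn(\ell)=-2\int\phi\,\frac{dg}{d\alpha}\,d\Lambda .
\]
The set $S$ is closed and totally disconnected. So the restrictions of such functions $\phi$ approximate uniformly every continuous function with compact support in $S$, with supports in a fixed compact set. Hence $\Lambda$ is invariant under translations in $\alpha$.

\emph{Step 3. Conclusion.} Let $S'=\supp\kappa\subset S$. If $p$ is in the support of the positive part of $\kappa$, then every horizontal ray from $p$ is a limit of rulings with $\epsilon_\ell=1$. The same holds for the negative part, with $\epsilon_\ell=-1$. So $H_p\subset\ptl E$ for every $p\in S'$.

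On $\{\nu_2>0\}$ we have $Z=\nu_2\DD$. So \eqref{eq:defect} shows that \eqref{eq:k1} holds in $\hh^1\setminus S'$, after any rotation. By Proposition~\ref{prop:sheets}, $\Sg'=\ptl E\setminus S'$ is a stable ruled surface. By invariance of domain, a plane contained in $\ptl E$ meets $\Sg'$ in an open and closed subset of $\Sg'$. Two different planes contained in $\ptl E$ are therefore disjoint, since their common line would have a point in $\Sg'$.

Let $\Sg''$ be a component of $\Sg'$ which meets no plane $H_p$ with $p\in S'$. Its rulings have no ends, because a ruling ending at $p\in S'$ lies in $H_p$. As in the proof of Theorem~\ref{thm:main}, $\Sg''$ is an open subset of a vertical plane, and it is a union of horizontal lines. Its boundary in that plane is a union of lines and is contained in $S'$, so it is empty. Thus $\Sg''$ is the whole plane.

We have shown that $\ptl E$ is a union of disjoint planes. The measure $\mu$ dominates the sum of their area measures, so only finitely many of them meet any ball.
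\end{proof}

\begin{remark}
\label{rem:sharp}
The hypothesis $\mathcal H^1(S)=0$ cannot be replaced by any positive upper bound on $\mathcal H^1(S)$. The following example is of the type considered in \cite{R}. For $a>0$ let $c(x)=\max\{-a,\min\{a,x\}\}$ and $E=\{t+y\,c(x)>0\}$. Let $\varrho(x,y)$ be the distance in the plane to the segment $[-a,a]\times\{0\}$. A direct computation gives $\nu=(\varrho_y,-\varrho_x)$ on $\ptl E$ off the segment $\{(x,0,0):|x|\le a\}$. This formula defines a divergence-free unit horizontal field almost everywhere in $\hh^1$. Its mollifications show, by the usual calibration argument, that $E$ minimizes perimeter. The boundary of $E$ is not a union of planes, and its singular set is that segment, of length $2a$.
\end{remark}

\end{document}
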